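\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pu}{\mathbb{P}^1}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\area}{area}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{THM}{Theorem}
\renewcommand*{\theTHM}{\Alph{THM}}
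\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\subjclass[2020]{34M56; 12H05; 14D07}
\keywords{Isomonodromic deformations; Classical functions; Abelian integrals}

\begin{document}

\title[Classical isomonodromic deformations]{Classical isomonodromic deformations of logarithmic connections and unitary abelian integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which classical functions, in the sense of Painlev\'e and Umemura, can solve an isomonodromy equation with irreducible monodromy. The rank, the genus, the number of poles and the algebraic base of the deformation are arbitrary. In a non-resonant gauge, such a solution is classical if and only if it is an algebraic function of unitary abelian integrals and of abelian functions of integrals of the first kind. Both kinds of functions occur.

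We deduce that elementary solutions are algebraic, so that they correspond to finite braid group orbits. For rank three connections on the Riemann sphere, all the classical transcendents that occur come from the elliptic curve with hexagonal lattice.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the isomonodromic deformations of logarithmic connections that can be written with classical functions. Cousin \cite{Cou} treated the case of algebraic functions: on the Riemann sphere, under natural hypotheses, the universal deformation is algebraizable exactly when the monodromy has a finite braid group orbit. We pass from algebraic functions to all classical functions, in any rank and genus.

Let $\mathcal C\to S$ be a smooth projective family of connected curves over a smooth irreducible complex variety, and let $D$ be the union of $n\geq 0$ disjoint sections. Put $K=\C(S)$. An \emph{isomonodromic deformation} $(\nabla_s)$ over a ball $\Delta\subset S$ is the restriction to the fibers of a flat connection over $\mathcal C_{\vert\Delta}$ with logarithmic poles on $D$. It is \emph{non-resonant} if no residue has two eigenvalues that differ by a nonzero integer. When its monodromy is irreducible, it defines a section $y$ of the moduli space of connections. We call it algebraic, elementary or classical if the coordinates of $y$ are so. For a solution $(A_i)$ of the Schlesinger equations
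\[dA_i=-\sum_{j\neq i}[A_i,A_j]\dlog(t_i-t_j),\]
one may equivalently use the traces of the products of the $A_i$.

Following Umemura \cite{Ume}, a function is \emph{classical} if, on some ball, it belongs to the last term of a tower $K=K_0\subset\cdots\subset K_r$ of differential fields of meromorphic functions whose steps are of the following types.
\begin{enumerate}
\item[(C1)] A finitely generated extension of transcendence degree at most one. This covers algebraic equations and first order differential equations.
\item[(C2)] Adjunction of a fundamental solution of an integrable linear system with coefficients in $K_i$.
\item[(C3)] Adjunction of the coordinates of $\exp_B(f)$, where $B$ is a complex abelian variety and $f\in \Lie B\otimes K_i$.
\end{enumerate}

We single out two kinds of classical functions. Let $S'\to S$ be any dominant generically finite map. We write $A^\natural$ for the universal vector extension of an abelian scheme $A$; its invariant $1$-forms represent the differentials of the second kind of $A$.
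\begin{enumerate}
\item[(I)] \emph{Unitary abelian integrals}: the functions $\int_0^{a(s)}\omega_s$. Here $A$ is an abelian scheme over $S'$, $a$ is an algebraic section of $A^\natural$, and $\omega$ is an algebraic family of invariant forms which lies in a subconnection of the Gauss--Manin connection with \emph{unitary} monodromy. The case $a=0$ gives the periods of $\omega$.
\item[(II)] \emph{Abelian functions of integrals of the first kind}: the coordinates of $\exp_{B^\natural}(f)$. Here $B$ is a complex abelian variety and the coordinates of $f$ are primitives of holomorphic $1$-forms on a smooth projective model of $S'$. For an elliptic curve $B$, this amounts to substituting these primitives in the Weierstrass functions $\wp$ and $\zeta$.
\end{enumerate}
Our main result says that, for irreducible monodromy, a tower of any length can be replaced by these two steps.

\begin{THM}[Main theorem]\label{A}
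Let $(\nabla_s)$ be a non-resonant isomonodromic deformation with irreducible monodromy, of any rank $m$. The following are equivalent.
\begin{enumerate}
\item The deformation is classical.
\item The section $y$ is algebraic over a field generated by $K$ and finitely many functions of types \textup{(I)} and \textup{(II)}.
\end{enumerate}
\end{THM}

Non-resonance is a choice of gauge. Every logarithmic connection has a non-resonant birational model, defined over the algebraic closure of its field of definition. Thus, as in \cite[Corollary B]{Cou}, the theorem applies to all logarithmic connections with irreducible monodromy up to birational gauge transformations.

The next statement adds a condition to Cousin's equivalence. A function is \emph{elementary} if it is obtained from $K$ by algebraic extensions, exponentials and logarithms. By the \emph{universal family on $\Pu$} we mean the case where $D=\{t_1,\ldots,t_{n-3},0,1,\infty\}$, $n\geq4$, and the $t_i$ are the coordinates of $S$.

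\begin{THM}\label{B}
An elementary non-resonant isomonodromic deformation with irreducible monodromy $\rho$ is algebraic. For the universal family on $\Pu$, the following conditions on a non-resonant deformation with irreducible monodromy $\rho$ are therefore equivalent.
\begin{enumerate}
\item The class $[\rho]$ has a finite braid group orbit.
\item The deformation is algebraic.
\item The deformation is elementary.
\end{enumerate}
\end{THM}

The abelian varieties in Theorem \ref{A} are factors of Jacobians of special covers of degree at most $m$. In small rank they can be listed.

\begin{THM}\label{C}
Consider a non-resonant deformation of rank $m$ with irreducible monodromy, for the universal family on $\Pu$.
\begin{enumerate}
\item For $m=2$, it is classical if and only if it is algebraic.
\item For $m=3$, it is classical if and only if it is algebraic over a field
\[K\big(u_j,\zeta(u_j),\wp(v_k),\zeta(v_k)\big).\]
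Here $\wp,\zeta$ are the Weierstrass functions of the lattice $\Z[e^{2i\pi/3}]$, the $\wp(u_j)$ are algebraic over $K$, and the $v_k$ are complex linear combinations of $1$ and the $u_j$.
\end{enumerate}
\end{THM}

Neither kind of function can be removed from Theorem \ref{A}. Section \ref{examples} gives classical transcendental deformations with irreducible monodromy and four poles, in ranks $3$ and $5$.

\medskip
We now place these results among earlier ones.

For Painlev\'e VI, that is $(m,n)=(2,4)$, the classical solutions were studied by Watanabe \cite{Wat}. Mazzocco \cite{Maz} showed that the transcendental ones have reducible monodromy or a scalar local monodromy. She expected the same for all Garnier systems, with a definition of classical functions that treats one variable at a time; compare Theorem \ref{C}(1). Cantat and Loray \cite{CL} proved irreducibility of Painlev\'e VI in Malgrange's sense through the braid group action.

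In higher rank, Dubrovin and Mazzocco \cite{DM} asked which Schlesinger solutions are classical. They showed how reducible monodromy, or a scalar local monodromy, reduces a solution to smaller systems by linear equations. Theorem \ref{A} addresses the irreducible case, which their reductions leave. Explicit solutions in theta functions were found by Korotkin \cite{Kor}, and our examples are special cases of the direct image construction that he uses. Flat unitary summands of Hodge bundles go back to Fujita; Catanese and Dettweiler \cite{CD} showed that they can have infinite monodromy.

We do not list the finite orbits themselves. In rank two this is done in \cite{LT,LLL,BM}. It would be interesting to have a description of the monodromy of the transcendental solutions in Theorem \ref{A} as well.

\medskip
The proof starts, like Umemura's, from the last step of a tower. A linear step embeds $y$ in a family of isomonodromic deformations that depends rationally on a constant $c$. As $c\to\infty$, this family produces a spectral curve carrying a holomorphic form with constant periods. Spectral limits of isomonodromy equations are a classical theme, see \cite{Tak}, and flatness of spectral data is studied for Higgs bundles in \cite{HSZ}. Here the constancy of the area of the form, combined with the Painlev\'e property, forces the spectral curve to satisfy a linear equation over $K$ itself. This is what shortens the tower. Abelian steps need in addition a reciprocity law.

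Section \ref{secfields} recalls the differential algebra and draws consequences of the Painlev\'e property. Section \ref{secspectral} constructs the spectral curve and proves the reciprocity law. Section \ref{seclines} contains the area argument. Theorem \ref{A} is proved in section \ref{secmain}, and Theorems \ref{B} and \ref{C} in section \ref{secappl}.

\section{Classical functions and the Painlev\'e property}\label{secfields}

Functions of types (I) and (II) are classical, so only $(1)\Rightarrow(2)$ has to be proved in Theorem \ref{A}. From now on we fix a classical deformation as in that theorem, and a tower $K_0\subset\cdots\subset K_r$ containing the coordinates of $y$.

\subsection{Differential fields}\label{diff}
Choose $s_1,\ldots,s_d\in K$ that are coordinates on $\Delta$ and put $\delta_i=\partial/\partial s_i$. All our differential fields contain $K$, and a bar over a field denotes its algebraic closure.

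Let $F$ be an algebraically closed differential field and $G$ a connected complex algebraic group. Let $g$ be a point of $G$ with $\delta_ig\cdot g^{-1}\in\Lie G\otimes F$ for all $i$, in an extension with field of constants $\C$. If $g$ is generic over $F$, we call $F(g)$ a \emph{$G$-extension}. We use the following facts from Kolchin's theory \cite[Chapter VI]{Kol}.
\begin{itemize}
\item In general $g=g_0g'$, where $g_0\in G(F)$ and $F(g')$ is a $G'$-extension for a connected subgroup $G'\subset G$.
\item The group $G(\C)$ acts on a $G$-extension by the differential automorphisms $g\mapsto gc$, with fixed field $F$. If $G_1\subset G$ is connected and $F_1$ is the algebraic closure of its fixed field, then $F_1(g)$ is a $G_1$-extension of $F_1$.
\item A connected finite \'etale cover of $G_F$ comes from an isogeny $G'\to G$ over $\C$, and its function field is a $G'$-extension of $F$.
\end{itemize}
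When $G$ is linear we speak of a \emph{linear extension}. These are the Picard--Vessiot extensions of $F$, and they are purely transcendental. We denote by $F^{\lin}$ the closure of $F$ under algebraic and linear extensions.

Inside a differential closure of $K_r$, let $\kk$ be the closure of $K_r$ under algebraic extensions and $G$-extensions. Its field of constants is $\C$. Any finitely many elements of $\kk$ generate a differential field which is finitely generated as a field. By solving the successive equations, we can realize it as a field of meromorphic functions on a smaller ball, still denoted $\Delta$. We do this whenever we argue analytically.

\subsection{Abelian integrals}\label{abel}
We refer to \cite{BP} for the following. Let $A$ be an abelian variety over a differential field, and let
\[0\to W_A\to A^\natural\to A\to 0,\qquad a\mapsto\bar a,\]
be its universal vector extension. No proper algebraic subgroup of $A^\natural$ surjects onto $A$. The space $H_A=\Lie A^\natural$ is the first de Rham homology of $A$. It carries the Gauss--Manin connection $\nabla$ and contains $W_A$ as its Hodge subspace. Analytically $A_s^\natural=H_1(A_s,\C)/H_1(A_s,\Z)$.

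The expression $\ell(a)=\nabla\log a$ is rational in $a$ and its derivatives. It is additive in $a$, functorial in $A$, and equal to $\nabla$ on $W_A$. We call \emph{logarithm} of $a$ any $w\in H_A\otimes\kk$ with $\nabla w=\ell(a)$.

Suppose $A$ is defined over $\Kb$. By Deligne \cite[4.2.6, 4.2.9]{De2}, the connection $H_A$ is semisimple, and the identity component of the Zariski closure of its monodromy is a semisimple group. Let $w\mapsto w^{\un}$ be the projection of $H_A$ onto the sum of its unitary simple summands, along the other ones. Over $\Kb$, the functions of type (I) generate the same field as the coordinates of the vectors $w^{\un}$, for $w$ a logarithm of a point of $A^\natural(\Kb)$. Integrals of the first kind are of type (I), since they come from the Albanese variety, which is constant.

\begin{lemma}\label{fujita}
If $A$ is defined over $\Kb$ and $w\in W_A\otimes\kk$ is horizontal, then $w=w^{\un}$.
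\end{lemma}
\begin{proof}
Put $W_0=W_A$ and let $W_{j+1}$ be the common kernel of the linear maps $W_j\to H_A/W_j$ induced by the $\nabla_{\delta_i}$. Then $w\in W_j\otimes\kk$ for all $j$. The intersection of the $W_j$ is a subconnection contained in $W_A$. The flat hermitian form of a polarization is definite on it, so it is unitary.
\end{proof}

Now let $\Sigma$ be a smooth projective curve over $\kk$, not necessarily connected, and let $J=\mathrm{Pic}^0\Sigma$. Then $H_J=H^1_{dR}(\Sigma)$ and $W_J=H^0(\Sigma,\Omega^1)$. We differentiate rational forms by $\delta_i(f\,dz)=(\delta_if)dz$, where $z$ is a chosen function, nonconstant on each component, and $\delta_iz=0$. A form $\theta$ is \emph{horizontal} if every $\delta_i\theta$ is exact. This means that its periods are constant. In particular its residue divisor $\Res\theta$ has complex coefficients.

A divisor is \emph{balanced} if it has degree zero on each component. A form $\eta$ with simple poles and integral residue divisor $R$ defines a point of $J^\natural$ above $[R]\in J$, and $\ell(\eta)$ is given by the classes $[\delta_i\eta]$. Suppose that $\theta$ is horizontal and $\Res\theta=\sum\alpha_jR_j$, with $\alpha_j\in\C$ and $R_j$ integral and balanced. Choose forms $\eta_j$ with simple poles and residue divisors $R_j$. Then $h=[\theta-\sum\alpha_j\eta_j]$ belongs to $H_J$, and
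\begin{equation}\label{hor}
\nabla h+\sum\alpha_j\ell(\eta_j)=0.
\end{equation}

\subsection{Isomonodromic deformations}
Let $C$ be the generic fiber of $\mathcal C\to S$. Let $M\to S$ be the coarse moduli space of irreducible logarithmic connections with the rank and the exponents of $(\nabla_s)$, see \cite{Nit,Sim}. Its points over an algebraically closed field are the isomorphism classes of such connections. By non-resonance, a point of $M_s$ is determined by its monodromy. Moreover, its isomonodromic deformation exists over any ball of $S$ containing $s$, and is a holomorphic section of $M$; see \cite{De1,Mal} and \cite[\S3]{Cou}. This is the Painlev\'e property.

We view $y$ as a point of $M(\kk)$. Let $Y\subset M$ be the Zariski closure of its graph, so that $\C(Y)=K(y)$. Fix a nonconstant $z\in K(C)$. A logarithmic connection over a differential field is \emph{integrable} if, for each $i$, it extends to a logarithmic connection in the direction $\delta_i$, by an operator $\nabla_{\delta_i}$ that commutes with $\nabla_z$.

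\begin{lemma}\label{leaves}
The field $K(y)$ is differential, and $y$ is represented by an integrable connection over a finite extension of $K(y)$. There is a dense open set $Y^\circ\subset Y$ on which the $\delta_i$ are regular vector fields whose leaves are isomonodromic deformations.
\end{lemma}
\begin{proof}
The first order isomonodromic deformation along $\delta_i$ is obtained as follows. Choose over $K$ lifts $\xi_a$ of $\delta_i$, tangent to $D$, on affine open sets of $C$, and glue the trivial deformations by $1+\epsilon\nabla_{\xi_a-\xi_b}$, with $\epsilon^2=0$. This construction commutes with automorphisms of $\kk$ over $K$. Hence an automorphism that fixes $y$ also fixes $\delta_iy$, and $K(y)$ is differential.

The point $y$ is represented by a connection over a finite extension of $K(y)$. The existence of $\nabla_{\delta_i}$ is a system of linear equations. By relative GAGA it has a solution over a field of meromorphic functions, so it has one over that finite extension. Spreading out these operators gives $Y^\circ$.
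\end{proof}

\subsection{Uniform functions}
A point of $Y^\circ(\kk)$ above the generic point of $S$ is a \emph{solution} if it satisfies the differential equations defined by the $\delta_i$. Thus $y$ and its conjugates under differential automorphisms over $K$ are solutions.

\begin{definition}
The field $\U\subset\kk$ of \emph{uniform functions} is generated by $\Kb$, the coordinates of all solutions, and all $G$-extensions of $\Kb$.
\end{definition}

In this subsection $F\subset\kk$ is an algebraically closed differential field. Let $F(X)\subset\kk$ be a differential field which is the function field of an $F$-variety $X$. Realizing finitely many elements of $F$ as holomorphic functions turns $X$ into a family of varieties over $\Delta$, on which the $\delta_i$ are commuting rational vector fields. Their integral manifolds are the \emph{leaves of $X$}.

\begin{lemma}\label{cont}
Let $f\in F(X)$ belong to the compositum $F\U$. There are a dense open set $X^\circ\subset X$ and a ball $\Delta$ such that the restriction of $f$ to any germ of leaf of $X^\circ$ above $\Delta$ extends meromorphically to $\Delta$.
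\end{lemma}
\begin{proof}
Write $f$ as a rational function over $F$ of solutions $y_j$ and of generators $g_j$ of $G_j$-extensions of $\Kb$. Let $Z$ be a model of $F(X)(y_j,g_j)$ on which this expression and the $\delta_i$ are regular, and which maps to $X$, $Y^\circ$ and the $G_j$. Choose $X^\circ$ in the image of $Z$, and choose $\Delta$ so that all these data are realized over it. A germ of leaf of $X^\circ$ lifts to $Z$. Along the lift, the $y_j$ extend holomorphically to $\Delta$ by the Painlev\'e property, and so do the $g_j$.
\end{proof}

\begin{lemma}\label{unram}
Let $F(g)$ be a $G$-extension and let $f\in F\U$ be algebraic over it. Then $F(g,f)$ is the $G'$-extension defined by an isogeny $G'\to G$.
\end{lemma}
\begin{proof}
Let $X$ be the normalization of $G_F$ in $F(g,f)$. The leaves of $G_F$ are the graphs of $s\mapsto g(s)c$, $c\in G(\C)$. Each $gc$ is generic over $F$, so no leaf lies in a proper $F$-subvariety. Above a general point of any leaf, the sheets of $X$ therefore lie in $X^\circ$ and are separated by $f$. By Lemma \ref{cont}, the branches of $f$ along the leaf are meromorphic on $\Delta$.

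If $X\to G_F$ were not \'etale, it would be branched along a hypersurface. This hypersurface contains no leaf, so some leaf crosses it transversally at a general point. The branches of $f$ would be permuted nontrivially around this point, a contradiction.
\end{proof}

\begin{corollary}\label{points}
Let $A$ be an abelian variety over $F$ and $b\in A(F\U)$.
\begin{enumerate}
\item If $b\in A(F^{\lin})$, then $b\in A(F)$.
\item Let $B$ be a complex abelian variety, and let $g\in B^\natural(\kk)$ have $\ell(g)$ defined over $F$. If $b$ is algebraic over $F(g)$, then $Nb=\psi(\bar g)+b_0$ for an integer $N>0$, a homomorphism $\psi:B_F\to A$ and a point $b_0\in A(F)$.
\end{enumerate}
\end{corollary}
\begin{proof}
A rational map from a connected algebraic group to $A$ is a translate of a homomorphism, and the latter kills connected linear subgroups. Apply Lemma \ref{unram}, step by step for (1). For (2), a multiple of a homomorphism defined on an abelian subvariety of $B_F$ extends to $B_F$.
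\end{proof}

The next lemma is the theorem of Fuchs and Poincar\'e on first order equations, see \cite{Bui}.

\begin{lemma}\label{fuchs}
Suppose $F=F^{\lin}$, and let $F'\subset\kk$ be an algebraically closed differential extension of transcendence degree one. Either $F'\cap\U\subset F$, or $F'$ is the algebraic closure of a $B$-extension for an elliptic curve $B$.
\end{lemma}
\begin{proof}
Let $f\in F'\cap\U$, $f\notin F$. With its derivatives, it generates over $F$ the function field of a smooth projective curve $X$. Let $u$ be a uniformizer at a point of $X$. If $\delta_iu$ had a pole of order $\mu\geq1$ there, $\delta_i$ would have an integral curve in $X^\circ$ with $u\sim\mathrm{const}\cdot(s_i-s_i^0)^{1/(\mu+1)}$. This contradicts Lemma \ref{cont}.

So the $\delta_i$ are regular on $X$. Its Kodaira--Spencer classes vanish and it is defined over $\C$. The $\delta_i$ then differ from the trivial lifts by global vector fields. Genus at least two is excluded because $\kk$ has no new constants. In genus zero we get a Riccati system, which is excluded by $F=F^{\lin}$. In genus one we get a $B$-extension.
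\end{proof}

\begin{lemma}\label{traces}
Let $F(g)$ be a $G$-extension with $y=y(g)\in M(F(g))$. For $c\in G(\C)$, let $\rho_c$ be the monodromy of the solution $y(gc)$. For every loop $\gamma$, the function $c\mapsto\tr\rho_c(\gamma)$ is holomorphic on $G(\C)$. These functions determine $y(gc)$.
\end{lemma}
\begin{proof}
Fix $c_0$. Since $gc_0$ is generic, the rational map $y:G_F\dashrightarrow Y^\circ$ is regular at $(s,g(s)c_0)$ for general $s$. For $c$ near $c_0$ we may compute $\rho_c$ on this single fiber, where it varies holomorphically. The last assertion follows from irreducibility and non-resonance.
\end{proof}

\section{Spectral curves of degenerating connections}\label{secspectral}

\subsection{Local theory}
The first two lemmas are standard in the formal theory of equations with a small parameter; compare \cite[Chapter VII]{Was}. Derivations act coefficientwise on series in $\eps$.

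\begin{lemma}\label{split}
Let $O$ be a commutative ring with a derivation $\partial$, and let $\mathcal D=\eps^p\partial+\Phi(\eps)$ act on $O[[\eps]]^m$, with $p\geq1$. Suppose $\Phi(0)$ is block diagonal, with two blocks whose characteristic polynomials are coprime. Then this decomposition lifts to a unique $\mathcal D$-stable decomposition. It is preserved by any connection operator that commutes with $\mathcal D$.
\end{lemma}
\begin{proof}
If $\Phi',\Phi''$ are the blocks, the map $X\mapsto\Phi'X-X\Phi''$ is invertible. This allows us to remove the off-diagonal blocks order by order. By looking at the lowest order term, it also shows that a linear map between the two summands that commutes with $\mathcal D$ is zero. The other assertions follow.
\end{proof}

\begin{lemma}\label{slope}
Suppose $O$ is a field of characteristic zero and $\partial\neq0$. Let $(N,\nabla_\partial)$ be a differential module over $O((\eps))$. After replacing $\eps$ by a root, there are an integer $p\geq0$ and a lattice stable under $\eps^p\nabla_\partial$ such that, if $p>0$, the reduction $\Phi$ of $\eps^p\nabla_\partial$ is not nilpotent. The integer $p$ and, if $p>0$, the characteristic polynomial of $\Phi$ do not depend on the lattice.
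\end{lemma}
\begin{proof}
Take a cyclic vector $v$, with $\nabla_\partial^mv=\sum_{j=1}^m a_j\nabla_\partial^{m-j}v$. Let $p$ be the maximum of $0$ and the numbers $-\ord_\eps(a_j)/j$, and use the basis $(\eps^p\nabla_\partial)^jv$, $0\leq j<m$.

Let $\Lambda,\Lambda'$ be lattices stable under $\eps^{p}\nabla_\partial$, for any $p>0$. If $\eps\Lambda\subset\Lambda'\subset\Lambda$, both reductions are extensions of $\Lambda/\Lambda'$ and $\Lambda'/\eps\Lambda$, so they have the same characteristic polynomial. The general case follows from the chain $\Lambda'+\eps^j\Lambda$. If a smaller exponent had a stable lattice, this polynomial would be that of a nilpotent map. So $p$ is unique.
\end{proof}

\subsection{The spectral curve}\label{spec}
Let $c$ be a new constant and $\eps=c^{-1/e}$, with $e$ sufficiently divisible. Let $(V,\nabla)$ be an integrable connection on $C$ over $\kk((\eps))$ which defines a point of $M$. Apply Lemma \ref{slope} to $\nabla_z$ on $N=V\otimes\kk(C)((\eps))$. We call $\kappa=p/e$ the \emph{slope}, and we assume in this section that $\kappa>0$.

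Write the characteristic polynomial of $\Phi\,dz$ as
\[\lambda^m+q_1\lambda^{m-1}+\cdots+q_m,\qquad Q=(q_1,\ldots,q_m).\]
Take the reduced curve that it defines in $T^*C$, discard the zero section, and let $\Sigma\to C$ be the smooth projective model. It carries a tautological form $\lambda$, nonzero on every component. Let $r$ be the multiplicity of $\lambda$ as an eigenvalue; it is constant on each component. Let $T_C\subset C$ consist of $D$ and of the points where two distinct eigenvalues take the same value, and let $T\subset\Sigma$ be its preimage.

On each component of $\Sigma$, Lemma \ref{split} cuts out of the pullback of $N$ a summand of rank $r$ with leading eigenvalue $\lambda$. The connection form of its determinant is a series of rational forms on $\Sigma$,
\[\theta=\sum_{\nu\leq\kappa}\theta_\nu c^\nu,\qquad\theta_\kappa=r\lambda.\]
A change of generator adds $\dlog f$ to $\theta_0$, for a rational function $f$, and adds exact forms to the $\theta_\nu$ with $\nu<0$.

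\begin{proposition}\label{spectral}
\begin{enumerate}
\item The differential $q_j$ is regular outside $D$ and has poles of order at most $j-1$ on $D$. The form $\lambda$ is holomorphic on $\Sigma$.
\item The forms $\theta_\nu$ are horizontal.
\item Outside $T$, the residues of $\theta_0$ are integers, and those of the other $\theta_\nu$ vanish.
\end{enumerate}
\end{proposition}
\begin{proof}
The sections of $V$ that lie in the lattice form a reflexive sheaf $\V$ on the regular surface $C\times\mathrm{Spec}\,\kk[[\eps]]$. It is a vector bundle on which $\eps^p\nabla$ has logarithmic poles. The eigenvalues of the residues of $\eps^p\nabla$ lie in $\eps^p\C$, so $\Phi\,dz$ is logarithmic with nilpotent residues. This gives the bound for $q_j$. It also shows that $\lambda$ has at most logarithmic poles, with zero residues. This proves (1).

By Lemma \ref{split}, $\nabla_{\delta_i}$ preserves the summand defining $\theta$. It acts on the determinant as $\delta_i+\beta_i$, and commutation reads $\delta_i\theta=d\beta_i$. This is (2).

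At a point outside $T$ with local coordinate $w$, Lemma \ref{split} applies over $\kk[[w]]$. Hence $\theta$ is the sum of a regular form and of $\dlog f$, with $f\in\kk((w))((\eps))$. This gives (3).
\end{proof}

\subsection{A reciprocity law}
For a balanced divisor $R=\sum R_PP$ with complex coefficients, put $\int_R\lambda=\sum R_P\int^P\lambda$. Since $\lambda$ has constant periods, this function is defined up to an additive constant. Its derivatives belong to $\kk$ and, by Abel's theorem, they depend only on the class of $R$ in $J(\kk)\otimes\C$.

If $\theta_0$ had only simple poles, the classical reciprocity law would say that $\int_{\Res\theta_0}\lambda$ is constant. But $\theta_0$ can have poles of higher order on $T$, whose principal parts we do not control. The next result shows that they do no harm.

\begin{proposition}\label{recip}
There is a balanced complex divisor $R_T$, supported on $T$, such that $\int_{\Res\theta_0}\lambda-\int_{R_T}\lambda$ is constant.
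\end{proposition}
\begin{proof}
Fix a nonzero complex linear combination $\delta$ of the $\delta_i$. We differentiate only along the fibers and in the direction $\delta$. Analytically, we restrict to lines of $\Delta$, and curves over $\kk$ become surfaces. A $1$-form is written $A\,dw+B\,ds$, where $w$ is a local coordinate and $ds(\delta)=1$.

\smallskip
\emph{Step 1: the leading term in both directions.}
On $\det N$, write the two operators as $\partial_z+a$ and $\delta+b$. We have $a=O(\eps^{-p})$ and $\partial_zb=\delta a$, so the terms of $b$ of order less than $-p$ have coefficients in $\kk$. Subtracting a scalar from $\nabla_\delta$, we may assume that they vanish.

Let $p'\geq p$ be the larger of the integers that Lemma \ref{slope} attaches to $\nabla_z$ and $\nabla_\delta$. Add to our lattice its images under all the powers of $\eps^{p'}\nabla_\delta$. We get a lattice stable under both $\eps^p\nabla_z$ and $\eps^{p'}\nabla_\delta$, and we use it to define $\V$. The reduction $\Psi$ of $\eps^{p'}\nabla$ is a logarithmic $1$-form with values in $\mathrm{End}(\V/\eps\V)$, and $\Psi\wedge\Psi=0$. Its eigenvalues are multivalued forms $\lambda+\beta\,ds$. Here $\lambda$ is an eigenvalue of $\Phi\,dz$ if $p'=p$, and $\lambda=0$ if $p'>p$. These forms are closed, as one sees by splitting with Lemma \ref{split} and taking determinants.

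The eigenvalues sweep out a curve $\Sigma'$ in the rank two bundle of logarithmic $1$-forms. We claim that $\Sigma'$ is connected. Otherwise $\V/\eps\V$ splits into two $\Psi$-stable summands with no common eigenvalue at any point. Near any point, a constant combination of two commuting generators of the logarithmic vector fields separates these summands. Lemma \ref{split} lifts the splitting uniquely to a $\nabla$-stable one. The local projectors glue on the formal completion of $\V$, and the result is algebraic by the theorem on formal functions. This contradicts irreducibility.

Two closed eigenvalues with the same $\lambda$ differ by an element of $\kk\,ds$, so they do not meet unless they are equal. If $p'>p$, connectedness leaves a single eigenvalue. It is zero because $\tr\Psi=0$, and this contradicts the definition of $p'$. Thus $p'=p$. We also see that distinct components of $\Sigma'$ meet only above $T_C$.

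\smallskip
\emph{Step 2: a residue computation.}
Pull everything back to a Galois cover $Z\to C$ on which the eigenvalues of $\Psi$ are rational. Choose a basis $\mathbf e$ of the lattice over $\kk(Z)[[\eps]]$ which is compatible with the decomposition by eigenvalues of $\Phi$, and in which $\Psi$ is upper triangular. Let $\Psi_1,\ldots,\Psi_m$ be the diagonal entries. They are regular forms on $Z$. If $w$ is a local coordinate vanishing at $P\in Z$, let $\beta_i(P)$ be the coefficient of $ds$ in $\Psi_i$ at $w=0$.

At each $P$, choose a basis $\mathbf e_P$ of $\V$ over $\kk[[w,\eps]]$ whose reduction spans the same flag as that of $\mathbf e$. Then $\mathbf e_P=\mathbf eG$ with $G\in\mathrm{GL}_m(\kk((w))[[\eps]])$, and $G$ is upper triangular modulo $\eps$. Let $g_{P,i}$ be its diagonal entries modulo $\eps$.

When $P$ lies above $D$ we ask for more. The fiber $\V/w\V$ has a filtration by direct summands, stable under $\eps^p\nabla_\delta$, on whose graded pieces the residue is scalar. It is built from the kernels of the powers of $\Res\nabla-\alpha$, for the exponents $\alpha$. Two flags in $\V/(w,\eps)\V$ have a common adapted basis. Lifting it compatibly to $\V/\eps\V$ and to $\V/w\V$, and then to $\V$, we may assume that $\mathbf e_P$ is also adapted to this filtration, up to order.

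Let $\cA$ and $\cA_P$ be the connection matrices in $\mathbf e$ and $\mathbf e_P$. A dot denotes $\eps\partial_\eps$. We use the Chern--Simons type form $\sigma(\cA)=\tr(\cA\wedge\dot\cA)$. With $\gamma=dG\,G^{-1}$ and $X=\dot GG^{-1}=O(\eps)$, we have
\[\cA_P=G^{-1}(\cA+\gamma)G,\qquad\dot\cA_P=G^{-1}(\dot\cA+dX+[\cA,X])G.\]
By flatness, $\tr(\cA\wedge[\cA,X])=-2\tr(X\,d\cA)=O(\eps^{1-p})$. Therefore
\begin{align*}
\sigma(\cA_P)&=\sigma(\cA)+\tr(\gamma\wedge\dot\cA)+O(\eps^{1-p})\\
&=\sigma(\cA)-p\,\eps^{-p}\sum_i\dlog g_{P,i}\wedge\Psi_i+O(\eps^{1-p}).
\end{align*}
Take the residue at $w=0$ of the coefficient of $\eps^{-p}$. On the left we get $0$ if $P$ is not above $D$. If $P$ is above $D$, write $\cA_P=A\,dw/w+B\,ds$. At $w=0$ both $A$ and $B$ are block triangular, and the diagonal blocks of $A$ are constant scalars. So we get $-p\sum_i\alpha_{P,i}\beta_i(P)\,ds$, where the $\alpha_{P,i}$ are the exponents at $P$ in some order. Put $\alpha_{P,i}=0$ at the other points, and
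\[n_{P,i}=\alpha_{P,i}-\ord_Pg_{P,i}.\]
Almost all these numbers vanish. The residue theorem for the coefficient of $\eps^{-p}$ in $\sigma(\cA)$, and for that of $\eps^0$ in $\tr\cA$, gives
\begin{equation}\label{sum}
\sum_{P,i}n_{P,i}\beta_i(P)=0,\qquad\sum_{P,i}n_{P,i}=0.
\end{equation}

\smallskip
\emph{Step 3: balancing.}
Each $\Psi_i$ maps $Z$ to the normalization $\widetilde\Sigma$ of $\Sigma'$. Let $\widetilde R$ be the sum over $i$ of the images of $\sum_Pn_{P,i}P$. The number $\beta_i(P)$ is the value of the eigenvalue $\Psi_i$ on the tangent vector, above $\delta$, to the section of $\mathcal C$ defined by $P$. So it depends only on the image of $P$ in $\Sigma'$. We may thus move any amount of $\widetilde R$ between two points of $\widetilde\Sigma$ above the same point of $\Sigma'$ without changing \eqref{sum}. By Step 1, such moves above $T_C$ make $\widetilde R$ balanced. Then \eqref{sum} says that $\delta\int_{\widetilde R}\lambda=0$.

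Discard the components with $\lambda=0$ and push $\widetilde R$ to a divisor $R'$ on $\Sigma$. If $P$ is not above $T_C$, the decomposition by eigenvalues of $\Phi$ extends over $\kk[[w,\eps]]$. The sum of the $n_{P,i}$ in a block is then the residue of the $\eps^0$ term of the trace of that block of $\cA$. Hence, outside $T$, $R'$ agrees with the sum of $\deg(Z/C)\Res\theta_0$ and a principal divisor. We obtain a balanced divisor $R_T$ on $T$ with
\[\delta\int_{\Res\theta_0-R_T}\lambda=0.\]
The moves can be chosen so that its coefficients lie in the $\Q$-span of $1$, the exponents and the residues of $\theta_0$. This leaves countably many possible $R_T$. The equation is linear in $\delta$, and $\C^d$ is not a countable union of proper subspaces. So a single $R_T$ works for all $\delta$.
\end{proof}

\section{Lines of isomonodromic deformations}\label{seclines}

\subsection{Expansion at infinity}
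\begin{definition}
A \emph{line} is a $G$-extension $F(x)\subset\kk$, with $G=\mathbb G_a$ or $\mathbb G_m$, such that $y=y(x)$ belongs to $M(F(x))$ but not to $M(F)$. We put $y_c=y(x+c)$ in the additive case and $y_c=y(cx)$ in the multiplicative case.
\end{definition}

For $c\in G(\C)$ the point $y_c$ is a solution. For an indeterminate $c$, expansion in Puiseux series at $c=\infty$ gives an integrable connection as in section \ref{spec}.

\begin{proposition}\label{line}
Consider a line. In the multiplicative case, replace $x$ by $1/x$ if necessary. Then the slope $\kappa$ at $c=\infty$ is positive, and the following hold.
\begin{enumerate}
\item The curve $\Sigma$ has a model over $F$, with forms $\omega_\nu$ defined over $F$, such that
\begin{align*}
&\theta_\kappa=x^\kappa\omega_\kappa&&\text{if }G=\mathbb G_m,\\
&\theta_\kappa=\omega_\kappa,\quad\theta_{\kappa-1}=\omega_{\kappa-1}+\kappa x\,\omega_\kappa&&\text{if }G=\mathbb G_a.
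\end{align*}
\item Let $L\subset\kk$ be a field containing $K$ and the coordinates of all the $y_c$, $c\in G(\C)$; for instance $L=\U$. Then $Q$ is defined over $L$. For each $\nu$ we can write $\Res\theta_\nu=\sum_{j\geq0}\alpha_jR_j$, with $\alpha_0\in\Q^*$, $\alpha_j\in\C$, and $R_j$ integral and balanced with $[R_j]\in J(L)$. The $R_j$ are supported on $T$, except perhaps $R_0$ when $\nu=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The connection $y_c$ is defined over a finite extension of $\kk(c)$. Suppose its slope at $\infty$ is zero. A stable lattice has a basis defined over this finite extension, and in this basis the connection matrix has no pole along $\{c=\infty\}\times C$. Specialize at a general $s\in\Delta$. Along any loop that avoids a finite subset of $\mathcal C_s$, the matrix stays bounded as $c\to\infty$. So the functions of Lemma \ref{traces} are bounded near $\infty$. If this happened at every end of $G$ they would be constant, and $y$ would be defined over $F$. This proves the first assertion.

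The construction of section \ref{spec} can be made over $F$ for $y(x)$ at $x=\infty$. It gives a series $\sum\omega_\nu x^\nu$, from which $\theta$ is obtained by substituting $cx$ or $x+c$ for $x$. This is (1).

A rational function of $c$ that takes values in $L$ at infinitely many complex points has coefficients in $L$. So $y_c\in M(L(c))$. An automorphism of $\kk$ over $L$, acting on the coefficients of Puiseux series, therefore carries our connection to an isomorphic one. By Lemma \ref{slope} it fixes $Q$. It fixes $\Res\theta_\nu$ for $\nu\neq0$, and changes $\Res\theta_0$ by a principal divisor. Now choose the $\alpha_j$ linearly independent over $\Q$, with $1/\alpha_0$ an integer, and use Proposition \ref{spectral}(3). This gives (2).
\end{proof}

\subsection{Descent}
We keep a line and its spectral data. The field $F$ may lie high in the tower. We now show that the spectral data nevertheless come from its bottom.

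\begin{proposition}\label{areaprop}
Every element of $\U$ that is algebraic over $K(Q)$ lies in a linear extension of $\Kb$. In particular this holds for the coordinates of $Q$.
\end{proposition}
\begin{proof}
It is enough to treat an element $f\in\U$ that is integral over $\Kb[Q]$. Choose a finitely generated differential extension of $\Kb$ that contains $f$ and $Q$, and over which the components of $\Sigma$ and primitives of the $\delta_i\lambda$ are defined. Let $X$ be a normal projective model of it. Apply Lemma \ref{cont} to $f$ and to the coordinates of $Q$. Shrink $X^\circ$ so that all these data and the $\delta_i$ are regular on it.

For a tuple $Q$ of differentials on $\mathcal C_s$ as in Proposition \ref{spectral}(1), with roots $\lambda_1,\ldots,\lambda_m$, put
\[\Vert Q\Vert=\max_j\Vert q_j\Vert^{1/j},\qquad\area(Q)=\int_{\mathcal C_s}\sum_i\vert\lambda_i\vert^2.\]
Here $\Vert q_j\Vert$ is the norm of the coordinate vector in an algebraic basis. For $\Delta$ small, there is a constant $C_0$, independent of $s\in\Delta$, such that
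\begin{equation}\label{compare}
C_0^{-1}\Vert Q\Vert^2\leq\area(Q)\leq C_0\Vert Q\Vert^2.
\end{equation}
The upper bound holds because $\vert\lambda_i\vert\leq2\max_j\vert q_j\vert^{1/j}$ pointwise and $q_j$ has poles of order less than $j$. The lower bound follows by integrating $\vert q_j\vert^{2/j}\leq\mathrm{const}\sum\vert\lambda_i\vert^2$ over a disk.

Consider a germ of leaf of $X^\circ$. Along it the periods of $\lambda$ are constant, so $\area(Q)$ is constant by Riemann's bilinear relation. Now continue $Q$ meromorphically to $\Delta$. Outside a proper analytic subset, the normalized spectral curves form a smooth family, and the area is real analytic. The complement of that subset is connected, so the area is constant on it. By \eqref{compare}, $Q$ is holomorphic on $\Delta$ and
\[\Vert Q(s')\Vert\leq C_0\Vert Q(s)\Vert\qquad\text{for all }s,s'\in\Delta.\]
The continuation of $f$ still satisfies its monic equation. It is therefore holomorphic, and $\vert f(s')\vert\leq C_1(1+\Vert Q(s)\Vert)^N$, where $C_1$ and $N$ do not depend on the leaf. By Cauchy's estimates, for every multi-index $I$,
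\[\vert\delta^If\vert\leq C_I(1+\Vert Q\Vert)^N\]
at all points of $X^\circ$ above a smaller ball.

The exponent $N$ does not depend on $I$. Thus the polar divisors of all the rational functions $\delta^If$ on $X$ are bounded by one fixed divisor. These functions span a finite dimensional space over $\Kb$, so $f$ satisfies an integrable linear system over $\Kb$.
\end{proof}

\begin{proposition}\label{descent}
There are an abelian variety $A$ over $\Kb$ and a surjective homomorphism $\varphi:J\to A$, defined over $\U$, such that $\varphi_*[\theta_\kappa]\neq0$.
\end{proposition}
\begin{proof}
Let $E$ be a linear extension of $\Kb$ containing $Q$, with group $G$. Then $J$ and $\theta_\kappa=r\lambda$ are defined over $E$. Let $H^0\subset H_J$ be the space of vectors over $E$ killed by the $\nabla_{\delta_i}$. It is a finite dimensional complex vector space, it contains $[\theta_\kappa]\neq0$, and $H^0\otimes_\C E$ injects into $H_J$.

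The Lie algebra of $G$ acts on $E$ by derivations that commute with the $\delta_i$. Since the Gauss--Manin connection is flat, it preserves $H^0$. Hence $H^0\otimes E$ is a subconnection of the Gauss--Manin connection relative to $\Kb$, and it extends without singularities to the whole variety $G_{\Kb}$.

Identify $\Kb$ with $\C$ as an abstract field. Then $J$ is an abelian scheme over an open subset of $G$. The monodromy of our subconnection factors through the abelian group $\pi_1(G)$. It is finite, because the connected monodromy group of $J$ is semisimple \cite[4.2.9]{De2}. After an isogeny of $G$ it is trivial, and $E$ is still contained in $\U$. By the theorem of the fixed part \cite[4.1.2, 4.4.3]{De2}, the invariant part of $H_J$ is the homology of an abelian subvariety $A_E$ with $A$ defined over $\Kb$. Take for $\varphi$ a projection onto $A_E$, up to isogeny.
\end{proof}

Homomorphisms of abelian varieties do not change under extension of an algebraically closed field. So $\varphi$ is also defined over $F$, for the model of Proposition \ref{line}(1).

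\section{Main result}\label{secmain}

Let $\A\subset\kk$ be the algebraic closure of the field generated over $K$ by all the functions of types (I) and (II). We have to show that $y\in M(\A)$.

\subsection{Linear steps}
\begin{definition}
An algebraically closed differential field $F\subset\kk$ is \emph{saturated} if it has the following property. For every abelian variety $A$ over $\Kb$, every $a\in A^\natural(F)$ with $\bar a\in A(\U)$, and every logarithm $w$ of $a$, the vector $w^{\un}$ is defined over $F$.
\end{definition}

Adding to $a$ an element of $W_A\otimes F$ adds the same element to its logarithms. So the condition depends only on $\bar a$.

\begin{lemma}\label{sat}
\begin{enumerate}
\item Let $F$ be saturated and let $F'\supset F$ be an algebraically closed differential field. If $F'\subset F^{\lin}$, or if $F'\cap\U\subset F$, then $F'$ is saturated.
\item Let $F=F^{\lin}$, let $B$ be a complex abelian variety, and let $g\in B^\natural(\kk)$ have $\ell(g)$ defined over $F$. Then $F$ and $\overline{F(g)}$ are saturated.
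\item The field $\A$ is saturated.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the points $\bar a$ to be considered are the same for $F$ and $F'$, by Corollary \ref{points}(1).

In (2), Corollary \ref{points}(2) reduces us to points $\psi^\natural(g)+a_0$ with $a_0\in A^\natural(F)$. Their logarithms satisfy linear equations over $F$, so they are defined over $F$.

For (3), let $\A_0\subset\Kb^{\lin}$ be the algebraic closure of the field generated by the functions of type (I). A given point $a$ is algebraic over $\A_0(g)$ for some $g=\exp_{B^\natural}(f)$ as in (II). Note that $g$ has coordinates in $\U$. Corollary \ref{points}(2) gives $N\bar a=\psi(\bar g)+b_0$, with $\psi$ defined over $\Kb$. Then $b_0\in A(\A_0)\cap A(\U)$, so $b_0\in A(\Kb)$ by Corollary \ref{points}(1). Lift it to $a_0\in A^\natural(\Kb)$. A logarithm of $\psi^\natural(g)+a_0$ is the sum of $\psi_*f$ and of a logarithm of $a_0$. Its unitary component is defined over $\A_0$.
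\end{proof}

\begin{proposition}\label{linear}
If $F$ is saturated and $y\in M(F^{\lin})$, then $y\in M(F)$.
\end{proposition}
\begin{proof}
By induction and Lemma \ref{sat}(1), we may assume that $y$ is algebraic over a single linear extension of $F$. By Lemma \ref{unram} we may assume that it is rational over this extension. The Galois group is generated by subgroups isomorphic to $\mathbb G_a$ or $\mathbb G_m$. If $y\notin M(F)$, one of them moves $y$. Replace $F$ by the algebraic closure of its fixed field, which is still saturated. We get a line $F(x)$, and we shall reach a contradiction by showing that $x\in F$.

Take $\varphi:J\to A$ as in Proposition \ref{descent} and put $\xi=\varphi_*[\theta_\kappa]$. It is a nonzero horizontal vector of $W_A\otimes\kk$. By Lemma \ref{fujita}, $\xi=\xi^{\un}$. As $\xi$ is a logarithm of $0$, it is defined over $F$.

In the multiplicative case, $\xi=x^\kappa\varphi_*[\omega_\kappa]$. So $x^\kappa\in F$, and $x\in F$.

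In the additive case, $\Res\theta_{\kappa-1}=\Res\omega_{\kappa-1}$ is defined over $F$. Decompose it as in Proposition \ref{line}(2) with $L=\U$, and choose the forms $\eta_j$ of \eqref{hor} over $F$. The points $a_j=\varphi^\natural(\eta_j)$ belong to $A^\natural(F)$ and satisfy $\bar a_j\in A(\U)$. Let $w_j$ be logarithms of the $a_j$. By \eqref{hor} and Proposition \ref{line}(1), there is $h_0\in H_A\otimes F$ such that
\begin{equation}\label{add}
\kappa x\,\xi+h_0+\sum\alpha_jw_j\quad\text{is horizontal.}
\end{equation}
The unitary components of this vector, of $h_0$ and of the $w_j$ are all defined over $F$. Hence so is $\kappa x\,\xi$, and $x\in F$.
\end{proof}

\subsection{Abelian steps}
\begin{proposition}\label{abelian}
Let $F=F^{\lin}$ contain $\A$. Let $B$ be a simple complex abelian variety, and let $g\in B^\natural(\kk)$ have $\ell(g)$ defined over $F$. If $y$ is algebraic over $F(g)$, then $y\in M(F)$.
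\end{proposition}
\begin{proof}
Suppose $y\notin M(F)$. Proper connected subgroups of $B^\natural$ are linear and $F=F^{\lin}$, so $g$ is generic. By Lemma \ref{unram}, after an isogeny of $B$ we have $y=y(g)\in M(F(g))$. Let $L$ be the field generated over $K$ by the $y(g+c)$, $c\in B^\natural(\C)$. It is a differential subfield of $\U\cap F(g)$, stable under $B^\natural(\C)$. It is finitely generated over $\C$, since the rational map $y$ involves only finitely many elements of $F$.

\smallskip
\emph{Step 1: every nonzero $v\in W_B(\C)$ defines a line.}
The functions of Lemma \ref{traces} are holomorphic on the torus $H_1(B,\C)/H_1(B,\Z)$. Expand them in its characters, which are indexed by $H^1(B,\Z)$. If $y$ were fixed by $\C v$, the classes that occur would vanish on $v$, and hence on its complex conjugate $v^*$. Then $y$ would be fixed by $\exp(\C v^*)$. As $v^*\notin W_B$ and $B$ is simple, the stabilizer of $y$ would surject onto $B$. It would be all of $B^\natural$, contrary to our assumption.

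So the subgroup $\C v$ defines an additive line $F_v(x)$, where translation of $g$ by $v$ acts as $x\mapsto x+1$. Consider its spectral data. The tuple $Q$ is defined over $L$, and also over $F$ by Proposition \ref{areaprop}. Thus $J$ and the points of $T$ are defined over $F$. Write $\Res\theta_0=\sum\alpha_jR_j$ as in Proposition \ref{line}(2), and put $b=[R_0]\in J(L)$. Since $L\subset F(g)$,
\[b=\psi(\bar g)+b_0,\qquad\psi:B\to J\text{ a homomorphism},\quad b_0\in J(F).\]
Translating $g$ shows that $\psi(B(\C))\subset J(L)$. So $\psi$ is defined over $L$.

\smallskip
\emph{Step 2: $\kappa=1$ and $[\theta_1]=\alpha_0\psi_*v$.}
Apply \eqref{hor} to $\theta_{\kappa-1}$. For the divisors supported on $T$, choose the forms $\eta_j$ over $F$. If $\kappa=1$ there remains $R_0$. We choose $\eta_0$ so that it represents $\psi^\natural(g)$ plus a point of $J^\natural(F)$; this is possible by adding a holomorphic form. All the $\ell(\eta_j)$ are then defined over $F$. Since $F=F^{\lin}$, the class $h$ of \eqref{hor} is defined over $F$.

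Now apply $x\mapsto x+1$. It fixes $h$ and adds $\kappa\theta_\kappa\neq0$ to $\theta_{\kappa-1}$. If $\kappa\neq1$ it fixes all the $\eta_j$, which is absurd. So $\kappa=1$. It then adds $\psi_*v$ to $\eta_0$ and fixes the other $\eta_j$, which gives the formula. In particular $\psi\neq0$, so its kernel is finite.

\smallskip
\emph{Step 3: one linear relation for each $v$.}
By Proposition \ref{recip}, there is a balanced complex divisor $R'$ on $T$ such that $\int_{R_0}\lambda$ and $\int_{R'}\lambda$ have the same derivatives. These derivatives are determined by $b$ and $Q$, so they belong to $L$. Averaging under the Galois group of $L$, we may assume that $R'$ is invariant. Write $R'=\sum\gamma_jR'_j$, with $R_j'$ integral and the $\gamma_j$ linearly independent over $\Q$. Then the $R'_j$ are balanced and defined over $L_1=L\cap\overline{K(Q)}$.

Let $\Theta$ be the rational polarization of $J$ obtained by multiplying the intersection form of each component of $\Sigma$ by $1/r$. Since $\theta_1=r\lambda$, Step 2 shows that $\int_R\lambda$ is a fixed nonzero multiple of $\Theta(\log[R],\psi_*v)$. This pairing depends only on the logarithm in $\Lie J$, because $W_J$ is isotropic. Let $\pi\in\mathrm{Hom}(J,B)\otimes\Q$ be the $\Theta$-orthogonal left inverse of $\psi$, and put $\Theta_v=\psi^*\Theta$. We obtain
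\begin{equation}\label{rel}
\Theta_v(\log\pi b,v)=\sum\gamma_j\Theta_v(\log\pi[R_j'],v)+\text{const}.
\end{equation}
The map $\pi$ is defined over $L$ and over $\overline{K(Q)}$, hence over $L_1$. By Proposition \ref{areaprop} and Corollary \ref{points}(1), we have $\pi[R'_j]\in B(\Kb)\otimes\Q$. A point of $B(\Kb)$ is a morphism to $B$ from a smooth projective model of a finite extension of $K$. So the right hand side of \eqref{rel} is an integral of the first kind.

\smallskip
\emph{Step 4: varying $v$.}
The point $\pi b\in B(L)\otimes\Q$ and the rational polarization $\Theta_v$ of $B$ depend on $v$. But $B(L)/B(\C)$ is countable, because $L$ is finitely generated over $\C$, and there are countably many rational polarizations. So there is a basis of $W_B(\C)$ whose elements all give the same $\Theta_v$, and the same $\pi b$ modulo constant points.

A polarization pairs $\Lie B$ perfectly with $W_B$. By \eqref{rel}, all the coordinates of $\log\pi b$ are therefore integrals of the first kind. Thus $\pi b\in B(\A)\otimes\Q$. As $\pi b=\bar g+\pi b_0$ and $\A\subset F$, we get $\bar g\in B(F)$. This contradicts the genericity of $g$.
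\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{A}]
Refining the tower, we may assume that the abelian varieties in the steps (C3) are simple. Put $F_0=\A^{\lin}$ and $F_{i+1}=(F_iK_{i+1})^{\lin}$. Then $y\in M(F_r)$. Suppose $y\in M(F_{i+1})$. We show that $y\in M(F_i)$.

For a step (C2), or an algebraic step, $F_{i+1}=F_i$.

For a step (C3), lift $f$ to $\Lie B^\natural\otimes F_i$ and put $g=\exp_{B^\natural}(f)$. Then $F_{i+1}\subset F_i(g)^{\lin}$. By Lemma \ref{sat}(2) and Proposition \ref{linear}, $y$ is algebraic over $F_i(g)$. By Proposition \ref{abelian}, $y\in M(F_i)$.

For a step of transcendence degree one, put $F'=\overline{F_iK_{i+1}}$. If $F'\neq F_i$, Lemma \ref{fuchs} leaves two cases. In the first, $F'\cap\U\subset F_i$. Then $F'$ is saturated, so $y\in M(F')$ by Proposition \ref{linear}; as its coordinates are uniform, $y\in M(F_i)$. In the second, $F'$ is algebraic over a $B$-extension. Since $F_i$ is closed under quadratures, this is a step (C3) over $F_i$, which we have just treated.

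Thus $y\in M(\A^{\lin})$. By Lemma \ref{sat}(3) and Proposition \ref{linear}, $y\in M(\A)$.
\end{proof}

\begin{remark}\label{class}
Let $\mathcal S$ be a class of abelian varieties, stable under products and isogeny factors, that contains the Jacobians of the spectral curves of all lines. In Proposition \ref{linear}, saturation is used only for a quotient of such a Jacobian. In Proposition \ref{abelian}, $B$ is an isogeny factor of such a Jacobian, and the integrals of the first kind are combinations of logarithms of points of $B(\Kb)$. The proof therefore gives Theorem \ref{A} with all the abelian varieties in (I) and (II), including those that provide the integrals of the first kind, taken in $\mathcal S$.
\end{remark}

\section{Applications}\label{secappl}

\subsection{Elementary deformations}
\begin{proof}[Proof of Theorem \ref{B}]
Suppose $y$ is elementary and not algebraic. By Lemma \ref{unram}, the last useful step of an elementary tower gives a line $F(x)$ consisting of elementary functions. Take $A$ and $\xi=\varphi_*[\theta_\kappa]$ as in the proof of Proposition \ref{linear}.

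The horizontal vector $\xi$ has elementary coordinates. As $H_A$ has regular singularities, its differential Galois group over $\Kb$ is its connected monodromy group, which is semisimple. Such a group is unchanged by algebraic, $\mathbb G_a$- and $\mathbb G_m$-extensions of the base field. Hence $\xi$ is defined over $\Kb$. In the multiplicative case this gives $x^\kappa\in F$, a contradiction.

In the additive case we use \eqref{add}. Since $F\subset\Kb^{\lin}$, the $\bar a_j$ belong to $A(\Kb)$. Changing $h_0$, we may assume that $a_j\in A^\natural(\Kb)$. By semisimplicity there is a horizontal linear form $\mu$ on $H_A$, defined over $\Kb$, with $\mu(\xi)=1$. Then
\[\kappa x+I\in F,\qquad I=\sum\alpha_j\mu(w_j).\]
By the theorem of the fixed part, $\mu$ factors through a constant quotient $B$ of $A$. So $dI$ is a combination of pullbacks of an invariant form of $B^\natural$ by rational maps from a smooth projective variety. The induced maps to $B$ are morphisms, and $\pi_1(B^\natural)=\pi_1(B)$. Hence $dI$ has no residues.

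As $I$ is elementary, Liouville's theorem \cite{Ros} gives $dI=df_0+\sum c_k\dlog f_k$, with $f_k\in\Kb$ and constants $c_k$ that we may take linearly independent over $\Q$. The absence of residues forces the $f_k$, $k\geq1$, to be constant. So $I\in\Kb$ and $x\in F$, a contradiction.

For the universal family, $(1)\Rightarrow(2)$ follows from \cite[Theorem A]{Cou}: a connection with semisimple monodromy, finite orbit and mild germs at its poles has an algebraizable universal deformation, and non-resonant germs are mild. Conversely an algebraic deformation has finitely many branches, hence a finite orbit.
\end{proof}

\subsection{Small rank}
We consider the universal family on $\Pu$, with $\delta_i=\partial/\partial t_i$. Let $E_0$ be the elliptic curve $w^3=z(z-1)$, whose lattice is hexagonal.

\begin{lemma}\label{small}
Let $\pi:\Sigma\to\Pu$ be a connected cover of degree at most $3$ over $\kk$. Suppose $\Sigma$ has a nonzero horizontal holomorphic form $\lambda$ which is a section of $\pi^*\Omega^1(D)$. Then $\deg\pi=3$ and $\Sigma\simeq E_0$.
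\end{lemma}
\begin{proof}
Write $\lambda=\phi\,dz$ and $\delta_i\lambda=df_i$. Near a point above $z=b$, choose a coordinate $w$ with $w^k=z-b$, and a primitive $\sum I_jw^j$ of $\lambda$. Up to an element of $\kk$,
\[f_i=\sum(\delta_iI_j)w^j-(\delta_ib)\,\phi.\]
The function $\phi$ is regular if $b\notin D$, and has a pole of order less than $k$ otherwise. Above $\infty$ we argue in the same way with $1/z$. So $f_i$ has the poles of $\phi$ above $t_i$ and no others. In particular $\deg f_i<\deg\pi$.

Suppose all the $f_i$ are constant on $\Sigma$. Then $\lambda$ is a section of $\pi^*\Omega^1(D_0)$, with $D_0=\{0,1,\infty\}$, and this section vanishes above $D_0$. The $j$-th coefficient of its characteristic polynomial is a section of $(\Omega^1)^{\otimes j}((j-1)D_0)$, which has degree $j-3$. Hence $\deg\pi=3$ and $\phi^3$ is a nonzero multiple of $z^{-2}(z-1)^{-2}$. Thus $\Sigma\simeq E_0$.

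Suppose some $f_i$ is not constant. As $\Sigma$ is not rational, $\deg f_i=2$, $\deg\pi=3$, and there is a single point $P$ above $t_i$. The functions $f_i$ and $1/(z-t_i)$ have polar divisors $2P$ and $3P$, so $\Sigma$ is elliptic. Its modulus is constant, because $\lambda$ has constant periods. Since $\lambda$ has no zero, all the branch points of $\pi$ belong to $D$. If there are $k$ of them, their cross-ratios have transcendence degree $k-3$ over $\C$.

With $P$ as origin, $1/(z-t_i)$ is an affine function of $\wp'+\tau\wp$ for some $\tau\in\kk$. Thus $k\leq4$. By the Riemann--Hurwitz formula there is then a second totally ramified point $P'$. It is a $3$-torsion point, and it determines $\pi$ up to a M\"obius transformation. So the cross-ratios are constant and $k=3$. The cover is totally ramified above three points, hence cyclic, and $\Sigma\simeq E_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
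By Proposition \ref{spectral}, Lemma \ref{small} applies to every component of the spectral curve of a line. Use Remark \ref{class}. For $m=2$ we may take $\mathcal S=\{0\}$, and $y$ is algebraic. For $m=3$ we may take the abelian varieties isogenous to powers of $E_0$. The functions of type (I) are then algebraic over the $u_j$ and $\zeta(u_j)$ of the statement, and those of type (II) add the $\wp(v_k)$ and $\zeta(v_k)$.
\end{proof}

\subsection{Transcendental examples}\label{examples}
Both examples have poles $0,1,t,\infty$. They are direct images of rank one isomonodromic deformations under cyclic covers. Such a direct image has irreducible monodromy when the conjugates of the rank one character under the deck group are distinct. Its monodromy determines the character up to this finite group.

\begin{example}
Let $\jmath=e^{2i\pi/3}$ and let $u,\jmath u,\jmath^2u$, with $u=u(t)$, be the elliptic arguments of the three points of $E_0$ above $z=t$. Fix an irrational real number $\alpha$. Take a rank one isomonodromic deformation on $E_0$ with exponents $\alpha,-\alpha,0$ at these points. Its direct image has rank $3$ and is irreducible. Its exponents are $0,\frac13,\frac23$ at $0,1,\infty$ and $\alpha,-\alpha,0$ at $t$, so it is non-resonant.

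By the classical reciprocity law, the underlying line bundle on $E_0$ has argument $v=\mathrm{const}\pm\alpha(1-\jmath)u$. The connection is algebraic in $u$, $\zeta(u)$, $\wp(v)$ and $\zeta(v)$, so the deformation is classical. Since $\alpha(1-\jmath)\notin\Q(\jmath)$, the function $\wp(v)$ has infinitely many branches. It is algebraic over $K(y)$ and, by Corollary \ref{points}(1), it does not belong to $\Kb^{\lin}$. So functions of type (II) are needed.
\end{example}

\begin{example}
Let $\Sigma_t$ be the genus $4$ curve $w^5=z(z-1)(z-t)$. The nontrivial eigenspaces of the deck group in $H^1(\Sigma_t,\C)$ have dimension two. One of them is spanned by the holomorphic forms $dz/w^4$ and $z\,dz/w^4$, so it is unitary. Its monodromy is irreducible and infinite, since it has an irreducible Galois conjugate of signature $(1,1)$; this is an example of Catanese and Dettweiler \cite{CD}.

Let $\lambda_t=(f_0(t)+f_1(t)z)\,dz/w^4$ be a general horizontal section of this eigenspace. The connections $d+\lambda_t$ on the trivial bundle are isomonodromic. Their direct images form an irreducible deformation of rank $5$, with exponents $0,\frac15,\ldots,\frac45$ at each pole. It is given by the transcendental hypergeometric functions $f_0$ and $f_1$, which are rational in unitary periods. The connected differential Galois group of their equation is $\mathrm{SL}_2$, while functions of type (II) have commutative Galois groups. So functions of type (I) are needed.
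\end{example}

\end{document}
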